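\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem{DEF}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\vn}{\textnormal{vNa}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}

\title{Orthonormal bases and frames generated by\\ measure preserving actions:\\ Banach's problem for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

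\begin{document}
\maketitle

\begin{abstract}
We show that every countable acylindrically hyperbolic group $\Gamma$ has a probability measure preserving action for which the orbit of one $\pm1$-valued function is an orthonormal basis of the square integrable functions with mean zero. This solves Banach's problem on simple Lebesgue spectrum for nonabelian free groups, nonelementary hyperbolic groups and many others. If $\Gamma$ has no nontrivial finite normal subgroup, every dual integrable representation is a Koopman representation, so the spectral multiplicity can be any positive real number. The invariant measures are limits of Riesz products built from small cancellation words, along which the bracket map can be computed exactly.
\let\thefootnote\relax\footnote{\textit{2020 Mathematics Subject Classification}: 37A30, 42C15, 20F67, 46L10.}
\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

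\section{Introduction}

Systems of translates, Gabor systems and multiresolution analyses are built from the orbit of one vector under a unitary representation. The basic problem about such an orbit is whether it provides stable expansions, and of which vectors. We study this problem for representations that come from actions on probability spaces. Here the existence of an orbit that is an orthonormal basis is a question going back to Banach.

Let $\Gamma$ be a countable group, $\lambda$ its left regular representation, and $\vn(\Gamma)$ the von Neumann algebra generated by $\lambda$, with its canonical trace $\tau$. A unitary representation $T$ on a separable Hilbert space $\mathcal H$ is \emph{dual integrable} if it admits a \emph{bracket map} $[\cdot,\cdot]$ with values in $L^1(\vn(\Gamma))$, defined by
$$
\langle \varphi,T(g)\psi\rangle=\tau\big([\varphi,\psi]\lambda(g)^*\big),\qquad g\in\Gamma .
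$$
Write $\langle\psi\rangle$ for the closed span of the orbit of $\psi$. Extending the abelian theory of \cite{HSWW}, Barbieri, Hern\'andez and Parcet \cite[Theorems 4.1 and A]{BHP} proved that $T$ is dual integrable exactly when it is contained in a countable multiple of $\lambda$, and that the orbit of $\psi$ is then
\begin{description}
\item[i)] an orthonormal basis of $\langle\psi\rangle$ if and only if $[\psi,\psi]=\Id$;
\item[ii)] a Riesz basis of $\langle\psi\rangle$ if and only if $[\psi,\psi]$ is bounded and invertible;
\item[iii)] a frame of $\langle\psi\rangle$ if and only if $[\psi,\psi]$ is bounded and is invertible on its support.
\end{description}

These criteria do not say whether $\langle\psi\rangle$ can be the whole space. The main examples in \cite{BHP} are measurable actions with a tiling set. For them the Zak transform shows that no orbit is complete unless the tiling set is an atom. At the opposite extreme are the probability measure preserving (p.m.p.) actions of infinite groups, which have no tiling set. The \emph{Koopman representation} of a p.m.p.\ action on $(X,\mu)$ is $T(g)\varphi=\varphi\circ g^{-1}$, acting on the space $L^2_0(X,\mu)$ of functions with mean zero.

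\begin{DEF}
A p.m.p.\ action has \emph{simple Lebesgue spectrum} if the orbit of some function is an orthonormal basis of $L^2_0(X,\mu)$, that is, if its Koopman representation is unitarily equivalent to $\lambda$.
\end{DEF}

\noindent Two standard examples show what is at stake.
\begin{itemize}
\item For the Bernoulli shift on $\{\pm1\}^\Gamma$, the coordinates $x_g$ form an orthonormal orbit. It is far from complete, since the products $x_{g_1}\cdots x_{g_n}$ of distinct coordinates, $n\geq2$, are orthogonal to it.
\item If $k$ is a countably infinite field, $k^\times$ permutes simply transitively the nontrivial characters of the compact dual of $(k,+)$. This action has simple Lebesgue spectrum, but the construction is tied to these particular groups.
\end{itemize}

The existence problem for $\Gamma=\Z$ is attributed to Banach \cite{Ulam}. See \cite{Dan} for its history, and \cite[Appendix H]{Kec} for the general question of which representations of a countable group are Koopman. Mathew and Nadkarni \cite{MN} found a transformation with a Lebesgue component of multiplicity two. Guenais \cite{Gue} obtained a Lebesgue component of multiplicity one for certain abelian torsion groups, and Prikhod'ko \cite{Pri} treated flows. We also recall the announcement of a solution for $\Z$, by a diffeomorphism of the three-torus \cite{OAI}. We quote it from memory and do not use it. We know of no earlier action of a nonelementary hyperbolic group whose Koopman representation is contained in a finite multiple of $\lambda$.

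Our main result solves the problem for all acylindrically hyperbolic groups. The definition of this class is recalled in Section \ref{sec:trees}.

\begin{TheoA}
Let $\Gamma$ be a countable acylindrically hyperbolic group.
\begin{description}
\item[i)] There is a shift invariant probability measure $\mu$ on $\{\pm1\}^\Gamma$ such that the coordinate functions $\{x_g\}_{g\in\Gamma}$ are an orthonormal basis of $L^2_0(\{\pm1\}^\Gamma,\mu)$.
\item[ii)] If $\Gamma$ is torsion free, $\mu$ can be chosen to be the Haar measure of a closed subgroup. Thus $\Gamma$ acts linearly on a vector space over $\Z/2\Z$, simply transitively on the nonzero vectors.
\end{description}
\end{TheoA}

The coordinates in i) are pairwise independent fair signs, and yet every square integrable function of them is, up to a constant, a linear series in them. The same method realizes all the other cases of the criteria above. The \emph{multiplicity} of a dual integrable representation is its dimension over $\vn(\Gamma)$.

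\begin{TheoB}
Let $\Gamma$ be a countable acylindrically hyperbolic group with no nontrivial finite normal subgroup.
\begin{description}
\item[i)] Every nonzero dual integrable representation of $\Gamma$ is unitarily equivalent to the Koopman representation of a p.m.p.\ action. In particular, every multiplicity $t\in(0,\infty]$ occurs.
\item[ii)] For every nonzero positive $F\in L^1(\vn(\Gamma))$ there are a p.m.p.\ action on some $(X,\mu)$ and a function $\psi$ with $\langle\psi\rangle=L^2_0(X,\mu)$ and $[\psi,\psi]=F$.
\end{description}
\end{TheoB}

\noindent The following groups are acylindrically hyperbolic, see \cite{Osin16}.
\begin{itemize}
\item {\bf Hyperbolic groups} that are not virtually cyclic. These include nonabelian free groups, surface groups of genus at least two, and many groups with property (T).
\item {\bf Coxeter groups} of finite rank that are irreducible, infinite and not affine \cite{CF}. Free groups and infinite Coxeter groups are the two families of infinite groups proposed for further study in \cite{BHP}.
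\item {\bf Mapping class groups} of closed surfaces of positive genus, and the groups $\mathrm{Out}(\mathbb F_n)$ for $n\geq2$.
\end{itemize}
Our method does not reach amenable groups or lattices of higher rank.

The proof keeps the function $f=x_e$ fixed and changes the measure. Suppose that the orbit of a bounded function $r$ is orthonormal and orthogonal to that of $f$, and write $r_g=T(g)r$. We multiply the measure by the Riesz product $\prod_g(1+\eps\,r_gf_{gw})$, where $w$ is a long word with small self-overlaps. This leaves a prescribed finite window and the bracket $[f,f]$ unchanged, and it moves a small part of $r$ into $\langle f\rangle$. The step can be repeated on the remainder. Positivity forces $\eps$ to be of order $j^{-1/2}$ at the $j$-th step, which is just large enough for the remainder to tend to zero.

The product generalizes the classical Riesz products over dissociate sets \cite{HZ}. Imposing one condition at a time by means of small cancellation words follows the pattern of \cite{Osin10,Hull}. A different inductive construction of orbit frames, in which the representation is fixed and the index set is chosen, appears in \cite{Oussa}.

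Section \ref{sec:prelim} collects the facts we need about brackets and about the geometry of $\Gamma$. In Section \ref{sec:riesz} we construct the Riesz products and compute their brackets. Theorem A i) and Theorem B are proved in Section \ref{sec:spectrum}. Section \ref{sec:examples} contains the proof of Theorem A ii) and some examples.

\section{Brackets and quasi-trees}\label{sec:prelim}

\subsection{Brackets of real functions}

Functions are real valued unless we say otherwise, and \emph{centered} means of mean zero. We write $\varphi_g=T(g)\varphi$, and $\|\varphi\|$ for the $L^2$ norm. Let $\R\Gamma\subset\vn(\Gamma)$ be the algebra of real trigonometric polynomials, where we write $g$ for $\lambda(g)$. For $c=\sum c(g)g\in\R\Gamma$, put $c\varphi=\sum c(g)\varphi_g$, and let $|c|_1$ and $\|c\|_2$ be the $\ell_1$ and $\ell_2$ norms of the coefficients. The second one is the norm of $L^2(\vn(\Gamma))$.

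If $\langle\varphi,\psi_g\rangle$ vanishes for all but finitely many $g$, the bracket is
$$
[\varphi,\psi]=\sum_{g\in\Gamma}\langle\varphi,\psi_g\rangle\, g\in\R\Gamma .
$$
Directly from this formula,
$$
[c\varphi,c'\psi]=c\,[\varphi,\psi]\,c'^*,\qquad [\varphi,\psi]^*=[\psi,\varphi],\qquad \tau([\varphi,\varphi])=\|\varphi\|^2 ,
$$
and $[\varphi,\varphi]$ is a positive operator. We call a family $(f^1,\dots,f^m)$ of centered functions \emph{wandering} if $[f^i,f^j]=\delta_{ij}\Id$.

\subsection{Acylindrically hyperbolic groups}\label{sec:trees}

An isometric action is \emph{acylindrical} if for every $s$ there are $R$ and $N$ such that, for any two points at distance at least $R$, at most $N$ group elements move both points by at most $s$. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a Gromov hyperbolic geodesic space. From now on $\Gamma$ is a countable group of this kind. We use two known facts.

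First, $\Gamma$ has a generating set, possibly infinite, whose Cayley graph is a quasi-tree on which the action is acylindrical and nonelementary \cite{Bal}. A quasi-tree is quasi-isometric to an $\R$-tree with only an additive error \cite{Kerr}. So if $d$ is this word metric and $|g|=d(e,g)$, there are an $\R$-tree $\Tr$, a map $g\mapsto\bar g$ from $\Gamma$ to $\Tr$, and a constant $C$ such that
\begin{equation}\label{eq:tree}
\big|\dist(\bar g,\bar h)-d(g,h)\big|\le C\qquad\text{for all } g,h\in\Gamma .
\end{equation}
The group need not act on $\Tr$.

Second, $\Gamma$ has a largest finite normal subgroup $K$, and there is an element $a$ with $|a^n|\to\infty$ such that $E=\langle a\rangle\times K$ is a proper subgroup with the following property:
\begin{equation}\label{eq:sep}
\sup_{g\notin E}\ \operatorname{diam}\{x\in E: d(x,gE)\le s\}<\infty\qquad\text{for every } s .
\end{equation}
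Indeed, one can choose a loxodromic element $a$ whose maximal virtually cyclic overgroup is $\langle a\rangle\times K$, and such overgroups are geometrically separated. See \cite[\S\S6.1--6.2]{DGO} and \cite[\S5]{Hull}.

It follows that
\begin{equation}\label{eq:mal}
E\cap gEg^{-1}=K\qquad\text{for } g\notin E ,
\end{equation}
because the powers of an element of infinite order in this intersection would form an unbounded subset of $E$ within distance $|g|$ of $gE$. Fix $b\notin E$. An element with finite conjugacy class commutes with nontrivial powers of $a$ and of $bab^{-1}$, so by \eqref{eq:mal} it lies in $E\cap bEb^{-1}=K$. Hence $\vn(\Gamma)$ is a factor when $K$ is trivial.

The next lemma provides the small cancellation words. Its proof is of a standard kind.

\begin{lem}\label{lem:word}
For arbitrarily large $\ell$ there is $w\in\Gamma$ such that every arc $I_g=[\bar g,\ol{gw}]\subset\Tr$ has length at least $20\ell$, and $I_g\cap I_{g'}$ has length at most $\ell$ whenever $gK\neq g'K$.
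\end{lem}

\begin{proof}
An arc $[\bar g,\ol{ga^n}]$ is contained in the broken path through the points $\ol{ga^j}$, so it lies within $|a|+C$ of the image of $gE$. By \eqref{eq:sep} there is $D_0$ such that two arcs of this form, belonging to different cosets of $E$, overlap in length at most $D_0$.

Put $k=220$ and let $N$ be large. Below, $O(1)$ denotes bounds independent of $N$, $g$ and $g'$. Choose $n_1,\dots,n_k$ with $|a^{n_i}|=(k+i)N+O(1)$, and set
$$
w_1=e,\qquad w_{i+1}=w_ia^{n_i}b,\qquad w=w_ka^{n_k},\qquad \ell=11kN .
$$
Let $P_i(g)=[\ol{gw_i},\ol{gw_ia^{n_i}}]$. This arc belongs to the coset $gw_iE$, and consecutive cosets are different. So consecutive arcs overlap by at most $D_0$, and each one starts within $O(1)$ of the end of the previous one. Since $\Tr$ is a tree and $N$ is large, $I_g$ consists of successive subarcs $Q_i(g)\subset P_i(g)$ of length $(k+i)N+O(1)$, separated by gaps of length $O(1)$. In particular its length is at least $k^2N=20\ell$.

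Suppose that $I_g\cap I_{g'}$ is longer than $\ell$. Then it contains four consecutive arcs $Q_i(g)$. Let $Q_i(g)$ be one of the middle two. It overlaps some $Q_j(g')$ by more than $D_0$, so $gw_iE=g'w_jE$. The neighbors of each of these two arcs belong to other cosets, and so overlap the other arc by at most $D_0$. Hence $Q_i(g)$ and $Q_j(g')$ coincide up to $O(1)$, and comparing lengths gives $j=i$. Thus $g^{-1}g'\in w_iEw_i^{-1}$ for two consecutive values of $i$. By \eqref{eq:mal}, $g^{-1}g'\in K$.
\end{proof}

\section{Riesz products}\label{sec:riesz}

\subsection{Admissible measures}

For a finite alphabet $\A$, let $\Gamma$ act on $\A^\Gamma$ by $(gx)_h=x_{g^{-1}h}$. A function is \emph{local} if it depends on finitely many coordinates, and $\|\varphi\|_\infty$ is its maximum modulus on $\A^\Gamma$. If $\varphi$ depends on the coordinates in $F$, then $\varphi_g$ depends on those in $gF$. For finite $A\subset\Gamma$, let $x_A=(x_g)_{g\in A}$, and let $\Tr(A)$ be the convex hull of $\{\bar g:g\in A\}$ in $\Tr$.

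\begin{DEF}
An invariant probability measure on $\A^\Gamma$ is \emph{admissible} if the following hold for finite sets $A,B\subset\Gamma$.
\begin{itemize}
\item[a)] There is $R>0$ such that $x_A$ and $x_B$ are independent whenever $\dist(\Tr(A),\Tr(B))\geq R$.
\item[b)] For every $n$ there is a finite set $\Phi\subset\Gamma$ such that $x_A$ and $x_B$ are independent whenever $A\cup B$ has cardinality and diameter at most $n$ and $A\Phi\cap B=\emptyset$.
\end{itemize}
\end{DEF}

Bernoulli measures are admissible, and so is the product of two admissible measures, on the product alphabet. For an admissible measure, the bracket of two centered local functions $\varphi,\psi$ belongs to $\R\Gamma$. Indeed, $\langle\varphi,\psi_g\rangle$ vanishes for large $|g|$ by a), and for all but finitely many of the remaining $g$ by b).

We say that a measure $\mu'$ on $(\A\times\mathcal B)^\Gamma$ \emph{extends $\mu$ over} a finite set $\Omega\subset\Gamma$ if the $\A$-components of $x_\Omega$ have the same law under $\mu'$ as under $\mu$. The alphabet $\mathcal B$ may be a single point. Functions on $\A^\Gamma$ are also regarded as functions on $(\A\times\mathcal B)^\Gamma$.

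\begin{lem}\label{lem:limit}
Let $\mu_n$ be invariant probability measures on $\A_n^\Gamma$, and let $\Omega_n$ be finite sets increasing to $\Gamma$, such that $\mu_{n+1}$ extends $\mu_n$ over $\Omega_n$. Then there is an invariant probability measure $\mu$ on $(\varprojlim\A_n)^\Gamma$ under which, for every $n$, the $\A_n$-components of $x_{\Omega_n}$ have the same law as under $\mu_n$.
\end{lem}

\begin{proof}
These laws are consistent, so Kolmogorov's theorem gives $\mu$. For large $n$, a given cylinder set and a given translate of it are both determined by the $\A_n$-components of $x_{\Omega_n}$. Hence they have the same measure.
\end{proof}

\subsection{The construction}

Fix an admissible measure $\mu$ and a finite set $\Omega\subset\Gamma$. Fix also a finite set $\N$ of centered local functions, an element $u\in\N$, a centered local function $r$, and numbers $v\geq0$ and $\eps>0$. We assume that
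\begin{equation}\label{eq:hyp}
\begin{gathered}
{[r,r]}=v\Id,\qquad [r,\varphi]=0\ \ (\varphi\in\N),\qquad \eps\,|K|\,\|r\|_\infty\|u\|_\infty\le1,\\
\|u\|=1,\qquad \langle u,u_k\rangle=0\ \ (e\neq k\in K).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:step}
For infinitely many $w\in\Gamma$, the Riesz product
$$
\mu'=\prod_{\kappa\in\Gamma/K}\Big(1+\eps\sum_{h\in\kappa}r_hu_{hw}\Big)\,\mu
$$
converges weakly to an admissible measure that extends $\mu$ over $\Omega$. Under $\mu'$, the functions in $\N$ and the function $r'=r-\eps v\,u_w$ are centered, and their brackets are
$$
[\varphi,\psi]'=[\varphi,\psi],\qquad [r',\varphi]'=0,\qquad [r',r']'=(v-\eps^2v^2)\Id\qquad(\varphi,\psi\in\N).
$$
\end{prop}

The proof takes up the rest of this section. Choose a finite set $F\supset\Omega\cup K$ containing the coordinates on which $r$ and the elements of $\N$ depend, and put $\rho=C+\max_{s\in F}|s|$. Take $w$ from Lemma \ref{lem:word}, with $\ell\geq R+2\rho$. There are infinitely many such $w$, since $|w|\geq20\ell-C$ and $\ell$ can be arbitrarily large.

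Say that a local function is \emph{carried by} a subtree $Y\subset\Tr$ if it depends only on coordinates $g$ with $\dist(\bar g,Y)\le\rho$. For example, $r_h$ is carried by the point $\bar h$. Neighborhoods of subtrees are subtrees, so a) gives the following principle.
\begin{itemize}
\item[(I)] Functions carried by two subtrees at distance at least $\ell$ are independent under $\mu$.
\end{itemize}
We often apply it as follows. Let $\pi$ be the nearest point projection of $\Tr$ onto an arc $J$, and consider a product of functions, each carried by a subtree. If an open subinterval of $J$ of length $\ell$ misses the projections of all these subtrees, then the integral of the product splits into the integrals of the factors on either side. We call this \emph{cutting} at the subinterval.

A finite set $S\subset\Gamma$ is \emph{sparse} if it has at most one element in each coset of $K$. Put
$$
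\Pi_S=\prod_{h\in S}r_hu_{hw}.
$$
The \emph{segments} of $S$ are the arcs $I_h$ with $h\in S$. Any two of them overlap by at most $\ell$. Each segment has two \emph{ends}, $\bar h$ and $\ol{hw}$, which carry the centered factors $r_h$ and $u_{hw}$. Ends are counted with multiplicity.

\begin{lem}\label{lem:ends}
Let $U$ be carried by a nonempty compact subtree $H$, and let $S$ be sparse. If $\int U\Pi_S\,d\mu\neq0$, then every end of $S$ lies within $2\ell$ of $H$.
\end{lem}

\begin{proof}
Let $z$ be an end at maximal distance $t$ from $H$, and suppose that $t>2\ell$. Let $z'$ be the point at distance $\ell$ from $z$ on the arc from $z$ to $H$. Let $Y$ be the component of $\Tr\setminus\{z'\}$ containing $z$. It is disjoint from $H$.

Consider a segment $[q,q^*]$ with $q\in Y$. By maximality of $t$, every end in $Y$ is within $\ell$ of $z'$. Hence $\dist(z',q^*)\geq19\ell$, the end $q^*$ is outside $Y$, and the segment contains $[z',q^*]$. Let $s$ be the length of the common part of $[z',q^*]$ and the arc from $z'$ to $H$. Either $s=t-\ell$, or
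$$
t\geq\dist(q^*,H)=(t-\ell-s)+(\dist(z',q^*)-s),
$$
in which case $s\geq9\ell$. In both cases $s>\ell$. Two segments with an end in $Y$ would therefore overlap by more than $\ell$. So $z$ is the only end in $Y$.

The factor at $z$ is centered and carried by $\{z\}$. The product of $U$ and all the other factors is carried by the subtree $\Tr\setminus Y$, which is at distance $\ell$ from $z$. By (I) the integral vanishes, a contradiction.
\end{proof}

A segment with both ends within $2\ell$ of a subtree meets it in an arc of length at least $16\ell$, whose endpoints are the projections of the two ends. For finite nonempty $A\subset\Gamma$, let $\Cs(A)$ be the set of cosets of $K$ containing some $h$ such that both ends of $I_h$ are within $2\ell$ of $\Tr(A)$. If $A$ has cardinality and diameter at most $n$, then
\begin{equation}\label{eq:count}
|\Cs(A)|\le n^2(n+C)/(2\ell).
\end{equation}
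To see this, note that every arc in $\Tr(A)$ lies in one of the arcs $[\bar g,\bar g']$ with $g,g'\in A$. Divide each of these into consecutive pieces of length $2\ell$. Each $I_h$ as above contains one of the pieces, and no piece serves two different cosets.

For a finite set $\Cs$ of cosets, let
$$
D_\Cs=\prod_{\kappa\in\Cs}\Big(1+\eps\sum_{h\in\kappa}r_hu_{hw}\Big)=\sum_{S\subset\bigcup\Cs,\ S\text{ sparse}}\eps^{|S|}\,\Pi_S .
$$
This function is nonnegative by \eqref{eq:hyp}. Lemma \ref{lem:ends}, with $H$ a point, gives $\int D_\Cs\,d\mu=1$. If $U$ depends on $x_A$, the same lemma shows that $\int UD_\Cs\,d\mu$ is the same for all $\Cs\supset\Cs(A)$. So the product converges to a probability measure $\mu'$, with
\begin{equation}\label{eq:mu}
\int U\,d\mu'=\sum_{S\text{ sparse}}\eps^{|S|}\int U\Pi_S\,d\mu=\int UD_\Cs\,d\mu\qquad(\Cs\supset\Cs(A)).
\end{equation}
The sum has finitely many nonzero terms. Left translations permute the sparse sets, so $\mu'$ is invariant. If $U$ depends on $x_F$, it is carried by the point $\bar e$, and only $S=\emptyset$ contributes. Thus $\mu'$ extends $\mu$ over $F$. In particular $r$, $r'$ and the elements of $\N$ are centered under $\mu'$.

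\subsection{Properties of the product}

\begin{lem}\label{lem:adm}
The measure $\mu'$ is admissible.
\end{lem}

\begin{proof}
Let $U$ and $V$ be functions of $x_A$ and $x_B$ respectively.

\emph{Property} a). Let $L=|w|+C$. This bounds the length of every $I_h$, and $L\geq20\ell$. Suppose that $\Tr(A)$ and $\Tr(B)$ are at distance at least $6L$. Identify the shortest arc $J$ between them with $[-D,D]$, where $D\geq3L$ and $\Tr(A)$ is attached at $-D$. Let $\pi$ be the projection onto $J$.

Let $S$ be sparse with $\int UV\Pi_S\,d\mu\neq0$. We claim that no segment of $S$ has a projection meeting $[-\ell,\ell]$. Suppose that $\pi(I_h)$ does, and put $s=\pi(\bar h)$. Consider any segment with an end projecting into $[s-5\ell,s+5\ell]$. Its projection lies within $2L+6\ell<D$ of $0$. By Lemma \ref{lem:ends} its ends are within $2\ell$ of $\Tr(A)\cup J\cup\Tr(B)$, and hence within $2\ell$ of $J$. So from the projection of that end it runs along $J$ for a length of at least $16\ell$, to the left or to the right. Two such segments running in the same direction would overlap by at least $6\ell$. Therefore at most one end besides $\bar h$ projects into $[s-5\ell,s+5\ell]$, and it belongs to another segment.

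We can thus cut once on each side of $s$, inside this interval. The middle factor is $r_h$, or $r_hr_{h'}$ with $h'\neq h$, or $r_hu_{h'w}$. Each of these has integral zero by \eqref{eq:hyp}. This contradiction proves the claim.

Let $\Gamma_-$ and $\Gamma_+$ be the sets of $h\in\Gamma$ for which $\pi(I_h)$ lies to the left and to the right of $[-\ell,\ell]$, respectively. No coset of $K$ meets both, because $\dist(\bar h,\ol{hk})\le\rho$ for $k\in K$. Using the claim and cutting at $0$, we get
$$
\int UV\,d\mu'=\Big(\sum_{S\subset\Gamma_-}\eps^{|S|}\int U\Pi_S\,d\mu\Big)\Big(\sum_{S\subset\Gamma_+}\eps^{|S|}\int V\Pi_S\,d\mu\Big),
$$
where the sums are over sparse sets. The first factor equals $1$ when $U=1$, and the second equals $1$ when $V=1$. So the factors are $\int U\,d\mu'$ and $\int V\,d\mu'$, as required.

\emph{Property} b). Suppose that $A\cup B$ has cardinality and diameter at most $n$, and let $\Cs=\Cs(A\cup B)$. By \eqref{eq:count}, $|\Cs|\le N$ for an integer $N$ depending only on $n$. The factor of $D_\Cs$ indexed by $hK$ depends on the coordinates in $hW$, where $W=KF\cup KwF$. The union of $A$, $B$ and these sets $hW$ has cardinality and diameter at most some $n'$ depending only on $n$. Let $\Phi$ be given by b) for $\mu$ and $n'$. We may assume that $e\in\Phi=\Phi^{-1}$.

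Form a graph whose vertices are $A$, $B$ and the sets $hW$ with $hK\in\Cs$, joining $Z$ to $Z'$ when $Z\Phi\cap Z'\neq\emptyset$. Put $\Phi'=\Phi(W^{-1}W\Phi)^N$. If $A\Phi'\cap B=\emptyset$, then $A$ and $B$ lie in different components. Write $\Cs=\Cs_1\sqcup\Cs_2$, where $\Cs_1$ consists of the cosets in the component of $A$. Then \eqref{eq:mu} and b) for $\mu$ give
$$
\int UV\,d\mu'=\int UD_{\Cs_1}\,d\mu\ \int VD_{\Cs_2}\,d\mu .
$$
As before, this shows that $x_A$ and $x_B$ are independent under $\mu'$.
\end{proof}

\begin{lem}\label{lem:brackets}
For $\varphi,\psi\in\N$,
$$
[\varphi,\psi]'=[\varphi,\psi],\qquad [r,\psi]'=\eps v\,[u_w,\psi],\qquad [r,r]'=v\Id+\eps^2v^2\big([u_w,u_w]-\Id\big).
$$
\end{lem}

\begin{proof}
Let $\varphi,\psi\in\N\cup\{r\}$ and $g\in\Gamma$. The function $\varphi\psi_g$ is carried by $J=[\bar e,\bar g]$. Call a sparse set \emph{aligned} if all its ends are within $2\ell$ of $J$. By Lemma \ref{lem:ends}, only aligned sets contribute to \eqref{eq:mu} for $U=\varphi\psi_g$.

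The segments of a nonempty aligned set $S$ meet $J$ in intervals of length at least $16\ell$ that overlap by at most $\ell$. Number them $I_{h_1},\dots,I_{h_n}$ from $\bar e$ to $\bar g$. Cutting in the middle of each interval gives
\begin{equation}\label{eq:chain}
\int\varphi\psi_g\Pi_S\,d\mu=\langle\varphi,\alpha_1\rangle\langle\beta_1,\alpha_2\rangle\cdots\langle\beta_{n-1},\alpha_n\rangle\langle\beta_n,\psi_g\rangle ,
\end{equation}
where $\{\alpha_i,\beta_i\}=\{r_{h_i},u_{h_iw}\}$ and $\alpha_i$ is the factor at the end nearer to $\bar e$. By \eqref{eq:hyp}, the number $\langle\beta_i,\alpha_{i+1}\rangle$ vanishes unless both functions are the $u$-factors of their segments. So \eqref{eq:chain} vanishes unless either $n=1$, or $n=2$ with $\alpha_1=r_{h_1}$ and $\beta_2=r_{h_2}$.

If $\varphi,\psi\in\N$, then in both cases one of them is paired with a translate of $r$. Only $S=\emptyset$ contributes, which proves the first formula.

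If $\varphi=r$ and $\psi\in\N$, the only possible contribution is from $S=\{e\}$. It equals $\eps v\langle u_w,\psi_g\rangle$ when this set is aligned. If $\langle u_w,\psi_g\rangle\neq0$, then $\dist(\bar w,\bar g)<\ell$ by (I), so the set is indeed aligned. This proves the second formula.

Finally let $\varphi=\psi=r$. The coefficient at $g=e$ is $v$, so let $g\neq e$. The only possible contribution is from $S=\{e,g\}$. It equals $\eps^2v^2\langle u_w,u_{gw}\rangle$ when this set is sparse and aligned. We check that it is so whenever $\langle u_w,u_{gw}\rangle\neq0$. In that case $g\notin K$, by \eqref{eq:hyp} and the normality of $K$, and $\dist(\bar w,\ol{gw})<\ell$ by (I). If one of $\bar w$ and $\ol{gw}$ were at distance more than $2\ell$ from $J$, the arcs from $J$ to these two points would share an initial part longer than $\ell$. That part would lie in $I_e\cap I_g$, which is impossible. The third formula follows.
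\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Only the brackets of $r'$ remain. By Lemma \ref{lem:brackets}, $[r',\varphi]'=0$ for $\varphi\in\N$. In particular $[r',u_w]'=0$. Since $[u_w,r]'=\eps v[u_w,u_w]$, we get
$$
[r',r']'=[r,r]'-\eps v\,[u_w,r]'=(v-\eps^2v^2)\Id .\qedhere
$$
\end{proof}

\section{Lebesgue spectrum}\label{sec:spectrum}

In this section $p$ is a nonzero projection in $\vn(\Gamma)$ with real Fourier coefficients. We require $p=\Id$ when $K$ is nontrivial. For Theorem A only the case $p=\Id$ is needed, and the estimates involving $\Id-p$ can be ignored.

\subsection{Absorbing a function into an orbit}

\begin{lem}\label{lem:absorb}
Let $\mu$ be admissible and let $(f^1,\dots,f^m,r)$ be a wandering family of local functions. Given a finite $\Omega\subset\Gamma$ and $\eta>0$, there are $c\in\R\Gamma$ and an admissible $\mu'$ extending $\mu$ over $\Omega$ such that $(f^1,\dots,f^m)$ is wandering for $\mu'$ and
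$$
\|r-cf^1\|_{L^2(\mu')}<\eta,\qquad \|c(\Id-p)\|_2<\eta .
$$
\end{lem}

\begin{proof}
Choose $q\in\R\Gamma$ with $\|q\|_2=1$ such that $\theta=q(\Id-p)$ satisfies $\|\theta\|_2<\eta/2$. If $p=\Id$, take $q=\Id$. Put $u=qf^1$ and $\N=\{f^1,\dots,f^m,u\}$. Then $u$ satisfies the conditions in the second line of \eqref{eq:hyp}. Define
$$
M_0=\max(1,\|r\|_\infty),\qquad M_{j+1}=M_j+\frac1{M_j},\qquad \eps_j=\frac1{|K|\,\|u\|_\infty M_j}.
$$
Start from $\mu_0=\mu$, $r^{(0)}=r$ and $v_0=1$, and apply Proposition \ref{prop:step} repeatedly with these $\eps_j$. We obtain admissible measures $\mu_j$ extending $\mu$ over $\Omega$, elements $w_j\in\Gamma$, and
$$
r^{(j+1)}=r^{(j)}-\eps_jv_j\,u_{w_j},\qquad v_{j+1}=v_j-\eps_j^2v_j^2 .
$$
Under $\mu_j$ the brackets within $\N$ are unchanged, $[r^{(j)},r^{(j)}]=v_j\Id$, and $[r^{(j)},\varphi]=0$ for $\varphi\in\N$. Since $0\le v_j\le1$, induction gives $\|r^{(j)}\|_\infty\le M_j$. So \eqref{eq:hyp} holds at every step.

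We have $M_j^2\le M_0^2+3j$, and hence $\sum\eps_j^2=\infty$. On the other hand $\sum\eps_j^2v_j^2\le1$. So the decreasing sequence $v_j$ tends to $0$. Take $n$ with $v_n<\eta^2$, and put
$$
\mu'=\mu_n,\qquad c=\sum_{j<n}\eps_jv_j\,w_jq .
$$
Then $r-cf^1=r^{(n)}$, which gives the first estimate.

For the second, note that $w\theta\to0$ weakly in $L^2(\vn(\Gamma))$ as $w$ leaves finite sets. There are infinitely many choices for each $w_j$, so we can make it satisfy
$$
2\Big|\Big\langle\sum_{i<j}\eps_iv_i\,w_i\theta,\ \eps_jv_j\,w_j\theta\Big\rangle\Big|<2^{-j-2}\eta^2 .
$$
Then $\|c(\Id-p)\|_2^2\le\|\theta\|_2^2\sum\eps_j^2v_j^2+\eta^2/2<\eta^2$.
\end{proof}

A general function is reduced to wandering ones by adding independent noise. By a \emph{field of signs} we mean a family of independent fair signs indexed by $\Gamma$, and we identify it with its coordinate at $e$.

\begin{lem}\label{lem:dilate}
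Let $\mu$ be admissible, let $(f^1,\dots,f^m)$ be a wandering family of local functions, and let $h$ be a centered local function with $[h,f^i]=0$ for all $i$. Let $\eta>0$. In the product of $\mu$ with finitely many independent fields of signs, there are local functions $r^1,\dots,r^n$ and elements $B_1,\dots,B_n\in\R\Gamma$ such that $(f^1,\dots,f^m,r^1,\dots,r^n)$ is wandering and $\|h-\sum_jB_jr^j\|<\eta$.
\end{lem}

\begin{proof}
After scaling $h$, we may assume that $B_1=[h,h]$ has $|B_1|_1\le1$. Then $0\le B_1\le\Id$. Define $B_{j+1}=B_j-B_j^2$. If $s_g$ is the sign of $B_1(g)$, then
$$
\Id-B_j=(1-|B_1|_1)\Id+\frac12\sum_g|B_1(g)|\,(\Id-s_gg)(\Id-s_gg)^*+\sum_{i<j}B_iB_i^* .
$$
So $\Id-B_j$ is a finite sum $\sum_kc_kc_k^*$ with $c_k\in\R\Gamma$. Take new independent fields of signs $\zeta^k$, and put $\xi^j=\sum_kc_k\zeta^k$. Then $[\xi^j,\xi^j]=\Id-B_j$. Starting from $h^1=h$, define
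$$
r^j=h^j+\xi^j,\qquad h^{j+1}=h^j-B_jr^j .
$$
Suppose that $[h^j,h^j]=B_j$, and that $h^j$ has zero bracket with the $f^i$ and with $r^1,\dots,r^{j-1}$. Then $r^j$ and $h^{j+1}$ also have zero bracket with these functions. Moreover $[r^j,r^j]=\Id$ and $[h^j,r^j]=B_j$. Hence $[h^{j+1},r^j]=0$ and $[h^{j+1},h^{j+1}]=B_{j+1}$, which completes the induction.

The iterates of $x\mapsto x-x^2$ decrease to $0$ on $[0,1]$. By the spectral theorem, $\|h^{n+1}\|^2=\tau(B_{n+1})\to0$. Finally, $h^{n+1}=h-\sum_{j\le n}B_jr^j$.
\end{proof}

\begin{prop}\label{prop:absorb}
Let $\mu$, $(f^1,\dots,f^m)$ and $h$ be as in Lemma \ref{lem:dilate}. Given a finite $\Omega\subset\Gamma$ and $\eta>0$, there are $c\in\R\Gamma$ and an admissible $\mu'$ extending $\mu$ over $\Omega$ such that $(f^1,\dots,f^m)$ is wandering for $\mu'$ and
$$
\|h-cf^1\|_{L^2(\mu')}<\eta,\qquad \|c(\Id-p)\|_2<\eta .
$$
\end{prop}

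\begin{proof}
Apply Lemma \ref{lem:dilate} with $\eta/2$, and choose $\eta'>0$ with $\eta'\sum_j|B_j|_1<\eta/2$. For $j=n,n-1,\dots,1$ in turn, apply Lemma \ref{lem:absorb} with tolerance $\eta'$ to the wandering family $(f^1,\dots,f^m,r^1,\dots,r^j)$, with $r^j$ in the role of $r$. This gives $c_j\in\R\Gamma$.

At each application, enlarge $\Omega$ so that it contains the coordinates on which $h-\sum_iB_ir^i$ and the errors $r^i-c_if^1$, $i>j$, depend. The norms of these functions are then preserved. The element $c=\sum_jB_jc_j$ satisfies both estimates.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem A, i)]
Let $\mu_1$ be the fair Bernoulli measure on $\{\pm1\}^\Gamma$, and let $f=x_e$. List the Walsh functions $\prod_{g\in A}f_g$, with $A$ finite, as $W_1,W_2,\dots$, each one infinitely often. We construct admissible measures $\mu_n$ for which $f$ is wandering, and finite sets $\Omega_n$ increasing to $\Gamma$. Start with $\Omega_1=\{e\}$.

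Given $\mu_n$ and $\Omega_n$, let $t_n=\int W_n\,d\mu_n$. The function
$$
h=W_n-t_n-[W_n-t_n,f]\,f
$$
is local and centered, and $[h,f]=0$. Apply Proposition \ref{prop:absorb} with $m=1$ and $p=\Id$. We get an admissible $\mu_{n+1}$ extending $\mu_n$ over $\Omega_n$, for which $f$ is wandering, and an element $c_n\in\R\Gamma$ with
\begin{equation}\label{eq:approx}
\|W_n-t_n-c_nf\|_{L^2(\mu_{n+1})}<1/n .
\end{equation}
Let $\Omega_{n+1}$ contain $\Omega_n$, the first $n$ elements in a fixed enumeration of $\Gamma$, and the coordinates on which the function in \eqref{eq:approx} depends.

Take the limit measure from Lemma \ref{lem:limit}, and let $\mu$ be its image on the original factor $\{\pm1\}^\Gamma$. Under $\mu$ the functions $x_g=f_g$ are centered and orthonormal, because this holds for every $\mu_n$. Also, \eqref{eq:approx} holds in $L^2(\mu)$ for every $n$. So every Walsh function lies in the closed span of $1$ and the $x_g$. The Walsh functions span a dense subspace of $L^2(\mu)$, over the real and over the complex numbers, and the result follows.
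\end{proof}

\subsection{Arbitrary multiplicity}

\begin{proof}[Proof of Theorem B]
Here $K$ is trivial, so $\vn(\Gamma)$ is a $\mathrm{II}_1$ factor. By the Murray--von Neumann theory, the nonzero subrepresentations of countable multiples of $\lambda$ are classified by their multiplicity $t\in(0,\infty]$. It therefore suffices for i) to realize every $t$. The Bernoulli shift on $[0,1]^\Gamma$ realizes $t=\infty$.

Let $t<\infty$ and fix an integer $m\geq t$. Identify $\vn(\langle a\rangle)\subset\vn(\Gamma)$ with $L^\infty$ of the circle. Let $p$ be the indicator function of the arc $\{e^{is}:|s|\le\pi t/m\}$. It has real coefficients, and $\tau(p)=t/m$.

Choose countably many bounded Lipschitz functions on $(\R^m)^\Gamma$, each depending on finitely many coordinates, whose span is dense in $L^2$ of every Borel probability measure. List them as $\phi_1,\phi_2,\dots$, each one infinitely often. For an $m$-tuple $y=(y^1,\dots,y^m)$ of functions, write $\phi(y)$ for $\phi$ evaluated at the process $(y_g)_{g\in\Gamma}$.

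At stage $n$ we have an admissible measure $\mu_n$, a wandering family of local functions $(f^{n,1},\dots,f^{n,m})$, a number $\delta_n>0$, an element $p_n\in\R\Gamma$ with $\|p_n-p\|_2\le\delta_n$, and a finite set $\Omega_n$. We put
$$
y^{n,i}=p_nf^{n,i},\qquad y^n=(y^{n,1},\dots,y^{n,m}).
$$
Start with $m$ independent fields of signs, $\delta_1=1$, $p_1=\Id$ and $\Omega_1=\{e\}$. To pass to stage $n+1$, let $h_n=\phi_n(y^n)-t_n$, where the constant $t_n$ makes $h_n$ centered under $\mu_n$.

\emph{Step 1: replacing the part outside $p$ by noise.} Let $\sigma\in\R\langle a\rangle$ be a Fej\'er mean of $p$, so that $0\le\sigma\le\Id$. By the Fej\'er--Riesz theorem, $\Id-\sigma^2=qq^*$ for some $q\in\R\langle a\rangle$. Add new independent fields of signs $\zeta^1,\dots,\zeta^m$, and set
$$
f^{n+1,i}=\sigma f^{n,i}+q\zeta^i .
$$
This family is wandering. Moreover
$$
[h_n,f^{n+1,i}]=[h_n,f^{n,i}]\,\sigma,\qquad \|p_n(f^{n+1,i}-f^{n,i})\|^2=2\tau\big(p_n(\Id-\sigma)p_n^*\big).
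$$
As $\sigma\to p$ in $L^2$, the last expression tends to $2\|p_n(\Id-p)\|_2^2\le2\delta_n^2$. So we can fix $\sigma$ such that
\begin{equation}\label{eq:decouple}
\sum_i\big\|[h_n,f^{n+1,i}](\Id-p)\big\|_2<\frac1{2n},\qquad \|p_n(f^{n+1,i}-f^{n,i})\|\le2\delta_n .
\end{equation}

\emph{Step 2: absorption.} Apply Proposition \ref{prop:absorb}, with tolerance $1/(2n)$, to the new family and the function $h_n-\sum_i[h_n,f^{n+1,i}]f^{n+1,i}$. Take as window a finite set containing $\Omega_n$ and the coordinates on which the functions $p_n(f^{n+1,i}-f^{n,i})$ depend. We obtain $\mu_{n+1}$ and elements $c_{n,i}\in\R\Gamma$ with
$$
\Big\|h_n-\sum_ic_{n,i}f^{n+1,i}\Big\|_{L^2(\mu_{n+1})}\le\frac1n,\qquad \sum_i\|c_{n,i}(\Id-p)\|_2\le\frac1n .
$$
Now choose $0<\delta_{n+1}\le\delta_n/2$ with $\delta_{n+1}\sum_i|c_{n,i}|_1\le1/n$, and then choose $p_{n+1}$. The new family is wandering for $\mu_{n+1}$, and the second estimate in \eqref{eq:decouple} still holds. Hence, in $L^2(\mu_{n+1})$,
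\begin{equation}\label{eq:stage}
\|y^{n+1,i}-y^{n,i}\|\le4\delta_n,\qquad \Big\|h_n-\sum_ic_{n,i}\,y^{n+1,i}\Big\|\le\frac3n .
\end{equation}
Let $\Omega_{n+1}$ contain $\Omega_n$ and the coordinates of the functions in \eqref{eq:stage}. Let it also contain $g$ and the coordinates of $y^{n+1,i}_g$, for all $i$ and for the first $n$ elements $g$ in an enumeration of $\Gamma$ that starts with $e$.

\emph{Step 3: the limit.} Let $\mu$ be given by Lemma \ref{lem:limit}. Then \eqref{eq:stage} holds in $L^2(\mu)$. So $y^{n,i}$ converges to a centered function $y^i$, with $\|y^i-y^{n+1,i}\|\le8\delta_{n+1}$. For each $g$,
$$
\langle y^i,y^j_g\rangle=\lim_n\delta_{ij}\,\tau(p_np_n^*g^{-1})=\delta_{ij}\,\tau(pg^{-1}).
$$
Thus the closed complex span $M$ of the orbits of $y^1,\dots,y^m$ is equivalent to $(L^2(\vn(\Gamma))p)^m$, which has multiplicity $t$.

By \eqref{eq:stage} and the choice of $\delta_{n+1}$, we have $\|h_n-\sum_ic_{n,i}y^i\|\le11/n$. For each fixed $\phi$ in our list, $\phi(y^n)\to\phi(y)$ in $L^2(\mu)$, and $\phi=\phi_n$ for infinitely many $n$. Hence $\phi(y)\in\mathbb C1\oplus M$. So $M$ is the whole space $L^2_0$ of the factor generated by the process $(y_g)_{g\in\Gamma}$. This proves i).

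For ii), apply i) to the left action of $\Gamma$ on the closed span of the orbit of $F^{1/2}$ in $L^2(\vn(\Gamma))$. The vector $F^{1/2}$ is cyclic there and has bracket $F$.
\end{proof}

\begin{rem}
The hypothesis on finite normal subgroups in Theorem B cannot be dropped. For $\Gamma=\mathbb F_2\times\Z/2\Z$, consider the part of $\lambda$ on which the central involution acts as $-1$. If this were a Koopman representation, every function in $L^2_0$ would have constant modulus. That is impossible when $L^2_0$ is infinite dimensional.
\end{rem}

\begin{rem}
The actions in Theorems A and B are mixing, because the matrix coefficients of $\lambda$ vanish at infinity. In a nontrivial mixing action, almost every stabilizer equals one fixed finite normal subgroup \cite{TD}. Hence these actions are essentially free.
\end{rem}

\section{Examples}\label{sec:examples}

\subsection{Algebraic actions}

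For torsion free groups one can take $\eps=1$ in the Riesz product, and each Walsh function is absorbed in a single step.

\begin{proof}[Proof of Theorem A, ii)]
We work on $\{\pm1\}^\Gamma$ with $f=x_e$. Consider the admissible measures for which $f$ is wandering and every Walsh function has integral $0$ or $1$. The fair Bernoulli measure is one of them.

Let $\mu$ be such a measure. Let $W$ be a Walsh function that is not almost everywhere equal to $1$ or to any $f_g$. Then $W$ is centered and $[W,f]=0$. The support of $[W,W]$ is the subgroup $\{g:W_g=W\text{ a.e.}\}$. It is finite by admissibility, and hence trivial. So $[W,W]=\Id$, and Proposition \ref{prop:step} applies with $r=W$, $u=f$, $\N=\{f\}$ and $\eps=v=1$.

The new measure $\mu'$ extends $\mu$ over any prescribed finite set, $f$ is wandering for it, and $W=f_w$ holds $\mu'$-almost everywhere. By \eqref{eq:mu}, the $\mu'$-integral of a Walsh function is a nonnegative integer, so it is again $0$ or $1$.

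Treat the Walsh functions one after another, enlarging the window each time so as to preserve the identities already obtained, and apply Lemma \ref{lem:limit}. For the limit measure $\mu$, the function $f$ is wandering and every Walsh function is almost everywhere equal to $1$ or to some $f_g$. So the $x_g$ are an orthonormal basis of $L^2_0(\mu)$.

The Walsh functions with integral $1$ form an invariant subgroup $N$ of the dual group of $\{\pm1\}^\Gamma$, and all others have integral $0$. Hence $\mu$ is the Haar measure of the annihilator of $N$. The quotient of the dual group by $N$ is a vector space over $\Z/2\Z$, and its nonzero elements are the distinct classes of the $f_g$.
\end{proof}

If $V$ is this vector space, then $V\rtimes\Gamma$ acts sharply $2$-transitively on $V$. Equivalently, every countable torsion free acylindrically hyperbolic group is the multiplicative group of a near-field. In particular, an infinite near-field can have a finitely generated multiplicative group.

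\subsection{Free groups and Coxeter groups}

For $\mathbb F_2=\langle a,b\rangle$ one can take $\Tr$ to be the Cayley tree, with $C=0$, and $w$ to be the explicit word of Lemma \ref{lem:word}. If the first Walsh function treated is $x_ex_a$, the first Riesz product is the Haar measure of
$$
\{x\in\{\pm1\}^{\mathbb F_2}:\ x_gx_{ga}=x_{gw}\ \text{ for all } g\}.
$$
The later steps impose infinitely many further relations of this kind, with longer and longer words. No two coordinates are ever identified.

Let now $\Gamma$ be an irreducible, infinite, non-affine Coxeter group of finite rank, and let $s$ be one of its reflections. The measure in Theorem A i) cannot be the Haar measure of a subgroup. If it were, the nontrivial character $x_ex_s$ would equal some $x_g$. But the first is fixed by $s$ and the second is not. For these groups the products $x_ex_s$ are nontrivial linear series in the coordinates, and the small steps of Lemma \ref{lem:absorb} replace the single step used above.

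\begin{thebibliography}{99}

\bibitem{Bal} S. H. Balasubramanya, \emph{Acylindrical group actions on quasi-trees}. Algebr. Geom. Topol. 17 (2017), 2145--2176.

\bibitem{BHP} D. Barbieri, E. Hern\'andez, J. Parcet, \emph{Riesz and frame systems generated by unitary actions of discrete groups}. Appl. Comput. Harmon. Anal. 39 (2015), 369--399. arXiv:1402.2177.

\bibitem{CF} P.-E. Caprace, K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}. Geom. Funct. Anal. 19 (2010), 1296--1319.

\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}. Mem. Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem{Dan} A. I. Danilenko, \emph{A survey on spectral multiplicities of ergodic actions}. Ergodic Theory Dynam. Systems 33 (2013), 81--117.

\bibitem{Gue} M. Guenais, \emph{Morse cocycles and simple Lebesgue spectrum}. Ergodic Theory Dynam. Systems 19 (1999), 437--446.

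\bibitem{HSWW} E. Hern\'andez, H. \v{S}iki\'c, G. Weiss, E. Wilson, \emph{Cyclic subspaces for unitary representations of LCA groups; generalized Zak transform}. Colloq. Math. 118 (2010), 313--332.

\bibitem{HZ} E. Hewitt, H. S. Zuckerman, \emph{Singular measures with absolutely continuous convolution squares}. Proc. Cambridge Philos. Soc. 62 (1966), 399--420.

\bibitem{Hull} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}. Groups Geom. Dyn.\ 10 (2016), 1077--1119.

\bibitem{Kec} A. S. Kechris, \emph{Global aspects of ergodic group actions}. Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem{Kerr} A. Kerr, \emph{Tree approximation in quasi-trees}. Groups Geom. Dyn. 17 (2023), 1193--1233.

\bibitem{MN} J. Mathew, M. G. Nadkarni, \emph{A measure preserving transformation whose spectrum has Lebesgue component of multiplicity two}. Bull. London Math. Soc. 16 (1984), 402--406.

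\bibitem{OAI} OpenAI, preprint on a diffeomorphism of the three-torus with simple Lebesgue spectrum, 2026 (reference not verified).

\bibitem{Osin10} D. Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}. Ann. of Math. 172 (2010), 1--39.

\bibitem{Osin16} D. Osin, \emph{Acylindrically hyperbolic groups}. Trans. Amer. Math. Soc. 368 (2016), 851--888.

\bibitem{Oussa} V. Oussa, \emph{Near-Parseval orbit frames for irreducible unitary representations: from mixing and expansion}. arXiv:2608.15182.

\bibitem{Pri} A. A. Prikhod'ko, \emph{On ergodic flows with simple Lebesgue spectrum}. Sb. Math. 211 (2020), 594--615.

\bibitem{TD} R. D. Tucker-Drob, \emph{Mixing actions of countable groups are almost free}. Proc. Amer. Math. Soc. 143 (2015), 5227--5232.

\bibitem{Ulam} S. M. Ulam, \emph{A collection of mathematical problems}. Interscience, New York, 1960.

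\end{thebibliography}

\end{document}
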